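# Collective Exploration of Arbitrary Graphs with a Polylogarithmic Competitive Ratio

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $k$ communicating agents can deterministically explore any unknown undirected graph in $O(m/k+D\log^2 k)$ rounds, where $m$ is the number of edges and $D$ is the largest distance from the starting vertex. The competitive ratio is $O(\log^2 k)$, which matches the best bound known for trees. For general graphs it was open whether any ratio $o(k)$ is achievable. The proof reduces synchronous graph exploration to asynchronous tree exploration, losing only a constant factor. We also obtain two results for energy-constrained agents on arbitrary graphs. One algorithm is simultaneously $O(1)$-competitive in energy and $O(\log^2 k)$-competitive in time. Another is $O(1)$-competitive for maximal exploration with a fixed energy budget.

## 1. Introduction

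### Model

Let $G$ be an unknown connected undirected graph with $n\ge2$ vertices, $m$ edges and distinct vertex identifiers. A team of $k\ge 2$ agents starts at a vertex $r$, and $D=\max_v \operatorname{dist}(r,v)$. In each round, each agent traverses one edge or stays put. Agents share all information instantly. We treat both standard models of discovery.

* In the **port model**, an agent sees the identifier and degree of its vertex and the port through which it entered. All edges must be traversed. Put $N=m$.
* In the **neighbor model**, an agent also sees the identifiers of the adjacent vertices. All vertices must be visited. Put $N=n-1$.

The *time* of an exploration is its number of rounds. Its *energy* is the largest number of moves made by one agent. Even with a map, both are at least $\max(N/k,D)$. Competitive ratios compare an algorithm with the optimum that has a map.

### Previous results

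**Trees.** Fraigniaud, Gąsieniec, Kowalski and Pelc [10] introduced collective exploration and obtained time ratio $O(k/\log k)$. Dynia, Łopuszański and Schindelhauer [8] proved a deterministic lower bound of $\Omega(\log k/\log\log k)$. Cosson and Massoulié improved the upper bound to $O(\sqrt k)$ [3] and recently to $O(\log^2 k)$ [4].

**General graphs.** The best known ratio was $O(k)$, attained by a single agent doing depth-first search. The existence of an $o(k)$-competitive algorithm is stated as open in [4]. Better bounds were known under additional assumptions:

* time $O(D)$ when $k\ge Dn^{1+\varepsilon}$, by Dereniowski et al. [6];
* near-optimal time on sufficiently dense graphs, by Brass, Vigan and Xu [2];
* ratio $O(\log^2 n)$ on grids with rectangular obstacles, by Ortolf and Schindelhauer [11];
* time $2m/k+O(D^2\log k)$ when agents are told their true distance to $r$, by Cosson, Massoulié and Viennot [5].

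**Energy.** A constant energy ratio is known for trees [8]. For graphs it follows from the piecemeal exploration algorithm of Duncan, Kobourov and Kumar [7], with the agents working one after another. Bampas, Chalopin, Das, Hackfeld and Karousatou [1] studied *maximal exploration*, in which each agent may make $B$ moves and the team must explore as much as possible. For trees they proved an upper bound of $3$ and a lower bound of $2.17$ on the ratio.

### New results

All three theorems hold in both models. The algorithms are deterministic and do not know $n$, $m$ or $D$.

**Theorem 1.** Every graph can be explored in $O(N/k+D\log^2 k)$ rounds. In particular, collective exploration of arbitrary graphs has competitive ratio $O(\log^2 k)$.

**Theorem 2.** Every graph can be explored with energy $O(N/k+D)$ and, simultaneously, in time $O((N/k+D)\log^2 k)$.

**Theorem 3.** Maximal exploration of arbitrary graphs has an $O(1)$-competitive algorithm, with no increase in $k$ or $B$. The objective is the number of traversed edges in the port model and the number of visited vertices in the neighbor model.

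Theorem 1 is the main result. The only external result used in its proof is the tree bound stated in Section 2.

### Idea of the proof

A spanning tree discovered online can be far deeper than $D$, because an agent on a long detour may be the first to reach a vertex. One can instead unfold $G$ into a tree of walks, as in [6]. This keeps the depth small, but each newly found shortcut may create another copy of a large region.

We build a tree of walks with linear size and depth $O(D)$, and run a tree algorithm on it. There are two ingredients.

First, we divide the exploration frontier into *pieces*, each served by one worker. Workers explore in a balanced order, which makes the total diameter of all pieces ever split linear. So whenever an agent is close to a piece, relative to the diameter of that piece, we can afford to split the piece and hire the agent. The tree algorithm is asynchronous, so it tolerates the agent's absence.

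Second, a piece that is far away can be treated as a single moving point. It needs only one walk heading towards it, called its *escort*. The worker of the piece makes a move in every round, and that move pays for extending the escort.

## 2. Preliminaries

### Asynchronous tree exploration

In this problem, $k$ agents start at the root of an unknown tree. At each step an adversary activates one agent, and the algorithm moves that agent along one edge. The edges at a node are revealed when the node is first visited.

Call a function $f\ge1$ *achievable* if a deterministic algorithm visits all nodes of every tree with $\nu$ nodes and depth $h$ within $O(\nu+kf(k)h)$ moves, for every activation sequence.

**Theorem A** (Cosson and Massoulié [4, main theorem]). For $k\ge2$, a deterministic algorithm explores every tree with $\nu$ nodes and depth $h$ within $2\nu+O(kh\log^2 k)$ moves, for every activation sequence.

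Using depth-first search for $k=1$, it follows that $f(k)=\log_2^2(2k)$ is achievable. Theorem 1 is therefore a consequence of the following reduction.

**Theorem 4.** If $f$ is achievable, then $k$ agents can explore every graph in $O(N/k+f(k)D)$ rounds.

The earlier bound $f(k)=k$ from [3], applied with $\lceil\sqrt k\rceil$ agents, already gives ratio $O(\sqrt k)$ on all graphs.

### Reduction to the neighbor model

Given $G$ in the port model, construct $G'$ as follows. Replace each edge $vw$, with port $p$ at $v$ and port $p'$ at $w$, by the path
$$v,\ (v,p),\ (w,p'),\ w.$$
An agent simulated at $v$ physically stands at $v$. An agent simulated at $(v,p)$ physically stands at the opposite endpoint $w$.

Each move in $G'$ is then one edge traversal in $G$, and it reveals the $G'$-neighbors of the vertex reached. Visiting all of $G'$ traverses all edges of $G$. The graph $G'$ has at most $3m+1$ vertices, all within distance $3D+1$ of $r$. It therefore suffices to prove Theorems 2 and 4 in the neighbor model, which we now adopt.

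The *known graph* consists of the edges incident with visited vertices. We write $d$ for distance in the current known graph. These distances never increase.

## 3. Pieces of the frontier

We maintain a *discovery tree* $T$, initially the single vertex $r$. To *open* a vertex $z$ of $T$ is to attach to it, as children, all its neighbors that are not yet in $T$. A vertex is opened at most once, and only after it has been visited. A visit does not automatically open it.

The unopened vertices of $T$ form the *frontier*. Distance in $T$ is denoted by $d_T$. Since $T$ lies in the known graph, $d\le d_T$.

The frontier is partitioned into *pieces*. Initially the only piece is $\{r\}$. A piece is stored as a full binary tree whose leaves are its vertices. The internal nodes of this binary tree are called *switches*. A switch $g$ has

* a fixed *pivot* $p(g)\in T$;
* a *radius* $b(g)\in\{2,4,8,\dots\}$;
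* a pointer to one of its two sides.

Following the pointers from the top of a piece $P$ leads to its *head* $z(P)$. The *width* $\sigma(P)$ is twice the radius of the top switch, or $0$ if $P$ is a singleton. There are two operations.

**Split $P$**, where $P$ is not a singleton. Remove the top switch. Its two sides become pieces. One of them has the old head as its head.

**Open the head $z$ of $P$.** Let $C$ be the set of children that $z$ receives in $T$.

* If $C=\emptyset$, delete the leaf $z$ and replace its parent switch by that switch's other side. If $P=\{z\}$, the piece disappears.
* If $C\ne\emptyset$, first *flip* every switch $g$ above $z$ with $d_T(p(g),z)=b(g)-1$. That is, reverse its pointer and double its radius. Then replace the leaf $z$ by any full binary tree with leaf set $C$. The $|C|-1$ new switches have pivot $z$, radius $2$ and arbitrary pointers.

Alternating between two sides with doubling depth is a classical search rule; compare layered graph traversal [9]. Here it serves to make splits cheap.

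When a switch $g$ is created, its sides consist of disjoint sets $C_0(g),C_1(g)$ of children of $p(g)$. The operations preserve the following property: every leaf on side $i$ of $g$ lies in the $T$-subtree of a vertex of $C_i(g)$, at $T$-distance less than $b(g)$ from $p(g)$. Hence
$$d_T(x,y)\le\sigma(P)\qquad\text{for all }x,y\in P. \tag{1}$$

If a piece survives an opening, the $T$-path from its old head to its new head is called a *jump*. The new head is either a child of the old head or an old member of the piece. So the length $\delta$ of the jump satisfies $1\le\delta\le\max(1,\sigma)$, where $\sigma$ is the old width.

An operation is *major* if it is a split, an opening in a singleton, or an opening that flips or removes the top switch. Its *width* is the width of the piece just before the operation. All other openings are *minor*. A minor opening leaves $\sigma$ unchanged and has $1\le\delta\le\sigma$.

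**Lemma 5.** In any sequence of operations containing $q$ openings:

1. the total length $J$ of the jumps is at most $40q$;
2. the major operations of width greater than $8$ have total width at most $32q$.

Consequently $J\le40n$, and the total width $S$ of all major operations is at most $48n$.

*Proof.* Consider $T$ at the end of the sequence. Let $h(x)$ be the largest number of vertices on a downward path that starts at $x$ and consists of opened vertices. For unopened $x$ put $h(x)=0$. For each switch ever created, define
$$\tau(g)=\min\Big(\max_{x\in C_0(g)}h(x),\ \max_{x\in C_1(g)}h(x)\Big).$$
The switches with pivot $p$ form a knockout tournament on the children of $p$, and $\tau(g)$ is the value of the loser at $g$. Every child except one of maximum value loses exactly once. Thus, for each opened $p$,
$$\sum_{g:\,p(g)=p}\tau(g)=\sum_{x\text{ child of }p}h(x)-(h(p)-1).$$
Summing over opened $p$ gives $\sum_g\tau(g)=q-h(r)\le q$.

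Let $b^*(g)$ be the last radius of $g$, and suppose $b^*(g)\ge8$. The last two flips of $g$ were caused by openings on opposite sides, at distances $b^*(g)/4-1$ and $b^*(g)/2-1$ from the pivot. Hence $\tau(g)\ge b^*(g)/4-1\ge b^*(g)/8$, and
$$\sum_{g:\,b^*(g)\ge8}b^*(g)\le8q. \tag{2}$$

Jumps of length at most $8$ contribute at most $8q$ to $J$. A longer jump comes from an opening that flips or removes a switch. Charge it to the highest flipped switch or to the removed switch, say $g$. Both heads lay below $g$ before the opening, so the jump has length at most twice the old radius of $g$. That radius is therefore at least $8$. Each radius of $g$ is charged at most once, because it is then doubled or $g$ is removed. So $g$ is charged at most $4b^*(g)$ in total, and (2) proves part 1.

A major operation of width $2b>8$ flips or removes a switch of radius $b\ge8$. The same geometric sum proves part 2.

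Finally, there are at most $n$ openings. There are also at most $n$ splits, since fewer than $n$ switches are created. Hence $S\le32n+8\cdot2n$. ∎

## 4. The algorithm for a given radius

Fix an integer $R\ge1$ and a tree algorithm $\mathcal A$ witnessing that $f$ is achievable. We describe an algorithm, valid for any $k\ge 1$, that visits every vertex within distance $R$ of $r$.

### 4.1 The tree of walks

We grow a rooted tree $U$. Each node $u$ has a depth $a(u)$ and a *location* $\pi(u)$ in $G$. The locations of a parent and its child are adjacent in the known graph.

Some nodes are *live*. Only live nodes receive children, and a node that stops being live never becomes live again. Each live node is a *guard* or an *escort*. Initially $U$ is a single guard located at $r$.

An escort belongs to a piece $P$, and each piece has at most one escort. The escort $u$ has a *route*, which is a walk in the known graph from $\pi(u)$ to $z(P)$. Let $\ell(u)$ be the length of the route. The *key* of the escort is
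$$\kappa(u)=a(u)+2\ell(u).$$

To *advance* an escort one step, give it a child located at the next vertex of its route. The child becomes the escort and inherits the rest of the route. The old node stops being live. Each step lowers the key by exactly $1$.

To *retire* the escort of $P$, advance it $4\sigma(P)$ steps and then turn it into a guard.

The following rules apply whenever the piece concerned has an escort.

* **(R1)** Immediately before a major operation on $P$, retire its escort.
* **(R2)** At a minor opening in $P$ with a jump of length $\delta$, first give the escort an extra child, located at the next vertex of its route, and make that child a guard. Then append the jump to the route and advance the escort $4\delta$ steps.
* **(R3)** If the escort has $\ell\le10\sigma(P)$ after (R2), or after Step 2 below, retire it.

### 4.2 Virtual agents and workers

Form a tree $\widehat U$ from the nodes of $U$ of depth at most $2R$. Replace each such node $u$ by a node $u^-$ with a single child $u^+$. For every retained child $x$ of $u$, make $x^-$ a child of $u^+$. Both $u^-$ and $u^+$ have location $\pi(u)$.

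We run $\mathcal A$ on $\widehat U$ with $k$ virtual agents, one for each real agent. A real agent is either *available* or a *worker*. An available agent stands at the location of its virtual agent. We say it is *at $u$* if its virtual agent is at $u^-$. The virtual agent of a worker is not activated.

Every piece has one worker. The worker has an *itinerary*, which is a known walk from its current position to the head. Each jump of the piece is appended to the itinerary. When the piece disappears, the worker is *dismissed*. It discards its itinerary, retraces its steps to the place where it was hired, and becomes available again.

Initially one agent is hired for the piece $\{r\}$, with an empty itinerary.

### 4.3 One round

Steps 1 and 2 are computations. Agents move only in Step 3.

**Step 1: update the pieces.** Apply the following rules, in any fixed order, until neither applies.

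* *Open.* If the head of a piece has been visited, open it.
* *Hire.* Suppose an available agent is at a guard $u$, and a non-singleton piece $P$ satisfies $d(\pi(u),z(P))\le20\sigma(P)$. Split $P$. The old worker keeps the part containing the old head. The available agent is hired for the other part, and its itinerary is a shortest known path to the head of that part.

By (1), this itinerary has length at most $21\sigma(P)$. Step 1 terminates because there are only finitely many openings and splits.

**Step 2: extend the escorts.** Let $X$ be the set of guards at which there is an available agent. The *candidates* for a piece $P$ are

* its current escort, if any, with its current route;
* each $u\in X$, with a shortest known path from $\pi(u)$ to $z(P)$ as its route.

For each piece that has a candidate, choose one with minimum key $a+2\ell$. Give it a child at the next vertex of that route. This child, with the rest of the route, is the new escort of the piece. One guard may be chosen by several pieces.

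After all pieces have been treated, all nodes of $X$ and all previous escorts stop being live. Then apply (R3).

**Step 3: move.** Each worker makes one move, along its itinerary or on its way back. The virtual agent of each available agent is activated once. The real agent copies the move chosen by $\mathcal A$, staying put if the location does not change. If $\mathcal A$ has visited all of $\widehat U$, available agents stay put.

## 5. Analysis

### 5.1 The algorithm is well defined

**Lemma 6.**

1. Routes are always long enough for the prescribed steps. Between updates, every escort satisfies $\ell>10\sigma$.
2. At any time, the virtual moves made so far form a valid execution of $\mathcal A$ on the current tree $\widehat U$. For every live node $u$ of depth at most $2R$, the node $u^+$ is unvisited.

*Proof.* For part 1, consider a guard $u\in X$ and a piece $P$ in Step 2. We have $d(\pi(u),z(P))>20\sigma(P)$. For non-singletons this holds because Hire does not apply. For singletons it holds because $\pi(u)$ is visited and $z(P)$ is not.

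By induction, every candidate therefore has $\ell>10\sigma$, and has $\ell\ge10\sigma$ after its step. Rule (R2) shortens a route by $3\delta\le3\sigma$ in total, leaving more than $7\sigma$. In all cases the $4\sigma$ steps of a retirement are possible. Rule (R3) restores the strict inequality, and by (R1) the width of a piece never changes while it has an escort.

For part 2, we argue by induction over rounds. If $u^+$ is unvisited, then $\mathcal A$ has not seen the children of $u^+$. Adding children to live nodes is therefore consistent with everything $\mathcal A$ has observed. After Step 2, each live node is either newly created or a guard outside $X$. In both cases no available agent is at it. Each virtual agent moves at most once in Step 3, so none enters $u^+$ for a live node $u$. ∎

### 5.2 The total work is linear

**Lemma 7.** Over the whole execution, workers make $O(n)$ moves, and $|U|=O(n)$.

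*Proof.* Itineraries consist of jumps and of the paths assigned by Hire. By Lemma 5, their total length $W$ satisfies
$$W\le J+21S=O(n).$$
Including their returns, workers make at most $2W$ moves.

After Step 1 every head is unvisited, so the worker of every piece has a nonempty itinerary. It moves along that itinerary in Step 3. Step 2 creates at most one node per piece, so it creates at most $W$ nodes over all rounds.

Rule (R2) creates at most $4J+n$ nodes. Rule (R1) creates at most $4S$.

It remains to count the nodes created by (R3). Follow an escort from the time it originates at a guard, when its route is longer than $20\sigma$. The width $\sigma$ stays constant during its life, and the route shortens only when the escort advances. If (R3) retires it, it has therefore already advanced at least $10\sigma$ steps through Step 2 and (R2). Charge the $4\sigma$ new nodes to these steps. In total, (R3) creates at most $W+4J$ nodes. ∎

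### 5.3 A shallow live node always remains

**Lemma 8.** Let $r=v_0,v_1,\dots,v_j$ be a path in $G$ that contains an unopened vertex. Let $v_i$ be its first unopened vertex. Then $v_i$ belongs to a piece $P$, and at least one of the following holds.

* **(G)** Some guard $u$ satisfies $a(u)+2d(\pi(u),v_i)\le2i$.
* **(E)** The piece $P$ has an escort $u$ with $\kappa(u)\le2i+2d_T(z(P),v_i)$.

In particular, at the end of each round there is a live node of depth at most $2i$.

*Proof.* Either $i=0$ or $v_{i-1}$ is opened, so $v_i$ is in the frontier. Initially (G) holds with $i=0$. Newly discovered edges cannot violate either condition. We check each other kind of update.

*Retirement.* Suppose the escort $u$ witnessing (E) is retired and becomes the guard $u'$. From $\pi(u')$ one can reach $v_i$ along the remaining route and then along $T$. By (E) and (1),
$$
\begin{aligned}
a(u')+2d(\pi(u'),v_i)&\le\kappa(u)-4\sigma(P)+2d_T(z(P),v_i)\\
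&\le2i+4d_T(z(P),v_i)-4\sigma(P)\le2i .
\end{aligned}
$$
So (G) holds. By (R1), it follows that (G) holds whenever a major operation is performed on $P$.

*A split, or the opening of a vertex other than $v_i$.* Condition (G) is unaffected. Condition (E) is unaffected by operations on other pieces. The only remaining case is a minor opening in $P$ while (E) holds. Let $\delta$ be the length of the jump. Rule (R2) changes the key by $2\delta-4\delta=-2\delta$, while $d_T(z(P),v_i)$ decreases by at most $\delta$. So (E) is preserved.

*The opening of $v_i$.* We first show that some guard satisfies the inequality in (G) for the old index $i$. This is clear unless the opening is minor and only (E) holds. In that case $z(P)=v_i$, so $\kappa(u)\le2i$. The guard $u'$ created by (R2) lies one step along the route to $v_i$, and hence
$$a(u')+2d(\pi(u'),v_i)\le\kappa(u)-1\le2i.$$
Now let $v_{i'}$ be the next unopened vertex of the path, if there is one. The vertices $v_i,\dots,v_{i'-1}$ are opened and hence visited, so $d(v_i,v_{i'})\le i'-i$. The same guard satisfies (G) for $i'$.

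*Step 2.* If (G) is witnessed by a guard outside $X$, it still holds afterwards. If it is witnessed by $u\in X$, then the key of $u$ as a candidate for $P$ is at most
$$a(u)+2d(\pi(u),v_i)+2d_T(v_i,z(P))\le2i+2d_T(z(P),v_i).$$
If (E) holds, the old escort is a candidate satisfying the same bound. The new escort has a smaller key than every candidate, so it satisfies (E) in both cases.

This proves the invariant. Under (G) we have $a(u)\le2i$ directly. Under (E), Lemma 6 and (1) give $\ell(u)\ge d_T(z(P),v_i)$, so $a(u)=\kappa(u)-2\ell(u)\le2i$. ∎

### 5.4 Running time

**Proposition 9.** All vertices within distance $R$ of $r$ are visited within $O(n/k+f(k)R)$ rounds.

*Proof.* Suppose such a vertex is still unvisited after $t$ rounds. Apply Lemma 8 to a shortest path from $r$ to it. We obtain a live node $u$ of depth at most $2R$. By Lemma 6 the node $u^+$ is unvisited, so $\mathcal A$ has not finished exploring the current tree $\widehat U$.

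This tree has depth at most $4R+1$, and it has $O(n)$ nodes by Lemma 7. Hence $\mathcal A$ has made $O(n+kf(k)R)$ moves.

In each of the $t$ rounds, each agent either made a worker move or had its virtual agent activated. There are $O(n)$ worker moves, so $kt=O(n+kf(k)R)$. ∎

**Proof of Theorems 4 and 1.** For $R=1,2,4,\dots$, run the algorithm from scratch for $\lceil cf(k)R\rceil$ rounds, where $c$ is a sufficiently large constant. After each stage, all agents retrace their steps to $r$. Stop when every known vertex has been visited. By connectivity, $G$ is then explored.

By Proposition 9, a stage succeeds once $R\ge\max\big(D,\ n/(kf(k))\big)$. The stage lengths grow geometrically, so the total time is $O(n/k+f(k)D)$. Section 2 transfers this bound to the port model, which proves Theorem 4. Theorem A then gives Theorem 1. ∎

## 6. Saving energy and time simultaneously

To save energy we let teams work in shifts. Changing shifts is cheap if all agents stay near $r$. We achieve this by postponing distant parts of the frontier, in the spirit of [7].

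**Proposition 10.** The bound of Proposition 9 can be achieved while every agent stays within known distance $25R$ of $r$.

*Proof.* A piece may now be *parked*, in which case it has neither a worker nor an escort. Open, Hire and Step 2 apply only to unparked pieces. We add three rules to Step 1. The first two take priority over all other rules of that step.

* **(P1)** If an unparked piece has $\sigma(P)>R$ or $d(r,z(P))>24R$, retire its escort if it has one, dismiss its worker, and park it.
* **(P2)** If a parked piece has $\sigma(P)>R$, split it into two parked pieces.
* **(P3)** If a parked piece has $d(r,z(P))\le2R$ and some agent is available, unpark the piece and hire that agent. Its itinerary is a shortest known path to the head.

*Distance from $r$.* Available agents are within known distance $2R$ of $r$, by the definition of $\widehat U$. Open and Hire are applied only to pieces of width at most $R$. An itinerary assigned by Hire therefore stays within distance $23R$ of $r$. An itinerary assigned by (P3) has length at most $4R$. Each jump starts within distance $24R$ of $r$ and has length at most $R$. So every agent stays within distance $25R$.

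*Work.* Rule (P2) is applied at most $S/R$ times, and every piece parked for its width is split by (P2).

Suppose instead that a piece is parked for its distance. When its worker was hired, the head was within distance $23R$ of $r$. A worker's head changes only by jumps, and known distances never increase. So the jumps appended to this worker's itinerary since its hiring have total length more than $R$. There are therefore at most $J/R$ such events.

Altogether $O(n/R)$ parked pieces are created. In particular, Step 1 still terminates. Each parked piece accounts for at most $4R$ additional itinerary steps under (P3). It also accounts for at most $4R$ additional nodes of $U$ under (P1), since a piece with an escort has width at most $R$. So Lemma 7 remains true.

*The invariant.* Lemma 6 is unchanged. In Lemma 8, parking retires the escort, so (G) holds whenever the piece of $v_i$ becomes parked. Rules (P2) and (P3) do not affect guards.

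It remains to check Step 2 when $X\ne\emptyset$, for paths of length at most $R$. In that case an agent is available and (P3) does not apply, so every parked head is at distance more than $2R$ from $r$. The path $v_0,\dots,v_i$ is known, so the piece $P$ containing $v_i$ satisfies
$$d(r,z(P))\le i+\sigma(P)\le2R.$$
Thus $P$ is unparked, and the argument of Lemma 8 applies. The proof of Proposition 9 now goes through unchanged. ∎

**Proof of Theorem 2.** Put $L=\min(k,\lceil\log_2^2(2k)\rceil)=\Theta(\log^2k)$. Form $L$ teams of $k'=\lfloor k/L\rfloor\ge k/(2L)$ agents each.

For $R=1,2,4,\dots$, simulate the algorithm of Proposition 10 with $k'$ agents for $cLR$ rounds, where $c$ is a sufficiently large integer. The number of rounds it needs is
$$O\big(n/k'+R\log^2(2k')\big)=O\big(L(n/k+R)\big).$$
So the stage succeeds once $R\ge\max(D,n/k)$.

Divide the stage into $L$ shifts of $cR$ rounds, one for each team. A team walks from $r$ to the current simulated positions, performs its shift, and walks back. The simulation is paused during these walks and ignores what is seen on them.

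Each agent makes at most $(c+50)R$ moves in the stage, and the stage takes $O(LR)$ rounds. Summing over stages gives energy $O(n/k+D)$ and time $O(L(n/k+D))$. ∎

## 7. Maximal exploration

**Proof of Theorem 3.** We use only the pieces of Section 3. Consider first the neighbor model.

Agents leave one at a time. If every vertex within distance $B$ of $r$ has been visited, we stop, and the outcome is optimal. Otherwise, when agent $i$ is about to leave, let $w$ be an unopened vertex nearest to $r$. It lies in the frontier, and a shortest path to it is known. Put $e_i=B-\operatorname{dist}(r,w)\ge0$. The sequence $e_i$ is nonincreasing.

* If $e_i<32$, the agent visits a nearest unvisited vertex.
* If $e_i\ge32$, first split pieces of width greater than $e_i/4$ until none remains. The agent walks to $w$, and then along $T$ to the head of the piece containing $w$. It repeatedly opens the head and follows the jump, until the piece disappears or its energy runs out.

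We may assume that all $k$ agents leave and that $G$ is not completely explored. Let $\mathrm{ALG}$ be the number of visited vertices, and let $q\le\mathrm{ALG}$ be the number of openings. An offline agent can visit at most $e_k+1$ of the vertices that remain unopened. Hence
$$\mathrm{OPT}\le q+\sum_{i=1}^k(e_i+1).$$

Agents with $e_i<32$ contribute at most $32\,\mathrm{ALG}$ to this sum, because each visits a new vertex. For every other agent, $e_i+1\le2e_i$, and there are two cases.

* The agent runs out of energy. Then its jumps have total length at least $3e_i/4$.
* Its piece disappears. That piece was created by a split, since otherwise $G$ would be explored. The split had width greater than $e_j/4\ge e_i/4\ge8$ for some $j\le i$. Each split is charged in this way at most twice.

By Lemma 5, the values $e_i$ of these agents sum to at most $\frac43\cdot40q+8\cdot32q$. Therefore $\mathrm{OPT}=O(\mathrm{ALG})$.

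In the port model, maintain the pieces in $G'$ but measure the initial walk in $G$. Stop if no new edge can be traversed within the budget. Otherwise, let $v$ be a vertex of $G$ nearest to $r$ such that $v$ or one of its port vertices $(v,p)$ is unopened, and put $e_i=B-\operatorname{dist}_G(r,v)$. All edges at nearer vertices have been traversed, so a shortest path to $v$ is known. The star formed by $v$ and its port vertices meets $T$ and is not entirely opened, so it contains a frontier vertex $w$.

If $e_i<32$, the agent traverses a nearest new edge. Otherwise we split as before. The agent walks to $v$ in $G$, reaches $w$ in at most one more move, and continues in the simulation of $G'$.

An agent that runs out of energy now has jumps of total length at least $3e_i/4-1$. An offline agent traverses at most $e_k$ edges that we leave untraversed. Finally $q\le3\,\mathrm{ALG}+1$, where $\mathrm{ALG}\ge1$ now counts traversed edges. The same charging gives $\mathrm{OPT}=O(\mathrm{ALG})$. ∎

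## 8. Concluding remarks

The optimal deterministic time ratio on arbitrary graphs now lies between $\Omega(\log k/\log\log k)$ and $O(\log^2k)$, the same interval as for trees. Closing this gap remains open. Our reduction uses synchrony in Lemma 7, where the moves of a worker pay for the growth of its escort, so it does not give a bound for asynchronous agents on graphs. We have not optimized constants, and on trees Theorem 3 does not improve the ratio $3$ of [1].
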